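\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hau}{\mathcal{H}}
\newcommand{\VV}{\mathscr{V}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\res}{\llcorner}
\DeclareMathOperator{\mdiv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title{Smooth approximation of integral varifolds\\ and the relaxation of generalized Willmore functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider integral varifolds of codimension one in $\R^N$, $N\geq3$, with finite energy
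$$W(V)=\int(1+|H|^p)\,d\|V\|,\qquad p>1.$$
We prove that every such varifold that is a boundary modulo $2$ is a limit of smooth embedded closed hypersurfaces, with convergence of the area and of the total mean curvature. Nothing is assumed on the singular set, and the parity condition is necessary by a theorem of White. We deduce that the truncated Willmore functionals $\Gamma$-converge, at every set $E$ of finite measure, to the least energy of a varifold that bounds $E$. We also obtain a coarea formula for relaxed functionals in all dimensions $N\ge3$, and we characterize the stationary varifolds that are limits of smooth hypersurfaces with vanishing total mean curvature.
\end{abstract}

\section{Introduction}

Let $N=m+1$ and $p>1$. For a bounded open set $E\subset\R^N$ with smooth boundary and for $u\in C_c^\infty(\R^N)$ we consider the generalized Willmore functionals
$$W(E)=\int_{\partial E}(1+|H|^p)\,d\Hau^m,\qquad F(u)=\int_{\R^N}|\nabla u|\Big(1+\Big|\mdiv\frac{\nabla u}{|\nabla u|}\Big|^p\Big)dx .$$
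By the coarea formula, $F(u)$ is the integral of the energies of the level sets of $u$. Neither functional is lower semicontinuous in $L^1$, so one has to study the relaxations $\overline W$ and $\overline F$.

In the plane they are well understood. By \cite{BDP,BM}, $\overline W(E)$ is the least energy of a system of non-crossing curves that bounds $E$, and Masnou and Nardi \cite{MN1} represent $\overline F$ by nested families of such systems. For $N\geq3$ it is known that relaxation does not change the energy of smooth sets and functions \cite{AM,LM,Sch,Me3}. A representation for nonsmooth ones is left open in \cite{MN1}. The missing step, singled out in \cite{MN2}, is to go back from a limit varifold to smooth sets while controlling the energy.

There is a natural candidate. Let $\VV(E)$ be the class of integral varifolds whose multiplicity is odd exactly on the essential boundary $\partial^*E$. By the theorems of Allard \cite{All} and White \cite{Wh}, if smooth sets converge to $E$ with bounded area and total mean curvature, then their boundaries subconverge to an element of $\VV(E)$. We address the converse question: is every element of $\VV(E)$ with finite energy such a limit, and can the curvature be made to converge?

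\begin{ex}
Let $V$ be the sum of two crossing circles in the plane. Smooth curves that converge to $V$ with small total curvature near a crossing contain two almost straight arcs, which must meet. So the curvature cannot converge. For two crossing spheres in $\R^3$ the obstruction disappears, since the intersection can be replaced by a small Scherk tower.
\end{ex}

A general varifold is much harder to handle than this example. Even with bounded mean curvature it may fail to be a union of graphs near each point of a set of positive measure \cite{Br}. There is no bound on its second fundamental form, so it cannot be deformed or cut off with a control of $H$. The smooth approximation theorems for cycles \cite{ABCD,CS} control only the mass, and the discrete approximations of \cite{BLM} control a regularized first variation. For stationary varifolds, the recent preprint \cite{OAI} bounds the dimension of the singular set by $m-1$, but a singular set of that dimension cannot be cut out at small cost. To our knowledge the question was open in this case too.

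We show in Theorem~\ref{main} that, for $N\geq3$, {\it parity is the only obstruction}. For every $V\in\VV(E)$ with finite energy there are smooth sets $E_h\to E$ such that
$$\partial E_h\to V\ \text{ as varifolds},\qquad \int_{\partial E_h}|H|\,d\Hau^m\to\int|H|\,d\|V\| ,$$
and the same holds with $\Phi(|H|)$ in place of $|H|$, for any given convex nondecreasing Lipschitz function $\Phi\ge0$.

This yields a representation formula. Let $\Phi_k(r)=r^p$ for $r\leq k$, extended by its tangent line for $r\geq k$. Let $W_k$ and $F_k$ be the functionals in which $|H|^p$ is replaced by $\Phi_k(|H|)$. They increase to $W$ and $F$, and their $\Gamma$-limits in $L^1$ are
$$\widehat W=\sup_k\overline{W_k},\qquad\widehat F=\sup_k\overline{F_k}.$$
We prove in Theorem~\ref{formula} that, for every set $E$ of finite measure,
$$\widehat W(E)=\min\{W(V):V\in\VV(E)\}.$$
Theorem~\ref{coarea} gives a coarea formula for continuous functions whose level sets may have arbitrary singularities. Theorem~\ref{local} states that a stationary integral varifold is a limit of smooth embedded hypersurfaces with $\int|H|\to0$ if and only if it is a cycle modulo $2$.

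The proof has three steps.
\begin{enumerate}
\item We show that the Hessian of the Newtonian potential of $\|V\|$ differs from $n\otimes n\,\|V\|$ by an $L^2$ function, after a small part of $V$ has been cut off. This is a form of Reilly's identity \cite{Re}, in the spirit of the estimates for positive divergence-free tensors in \cite{Se}. It implies that the total tilt-excess at scale $s$ is $O(s)$. With a cone-splitting argument as in \cite{CN}, it also implies that most non-flat balls look like half-hyperplanes with a common edge.
\item In flat balls we mollify the sheets of a Lipschitz approximation. Where sheets interact this creates an amount of curvature that need not vanish with $s$. We remove it by making nearby sheets stick together, using the projection that describes sticky particles \cite{NS}. The price is a family of edges with small angles.
\item Edges with small angles are replaced by rows of catenoids, as in \cite{Tr}. The other edges are replaced by Karcher's towers \cite{Ka}, as is done with Scherk's towers in \cite{Kap}.
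\end{enumerate}

Two questions remain open. The curvature that we add is small in $L^1$ but not in $L^p$. Thus we know that $\widehat W\leq\overline W$, but not whether equality holds. Also, our coarea formula does not cover functions whose level sets touch each other or need extra sheets of even multiplicity.

The paper is organized as follows. Section~\ref{prel} collects the tools and treats piecewise smooth varifolds. Section~\ref{approx} proves the approximation theorem. Section~\ref{relax} contains the representation formulas, and Section~\ref{bounded} the local result.

\section{Notations and preliminaries}\label{prel}

From now on $m\geq2$. We write $B(x,r)$ for open balls of $\R^N$, $cB$ for the ball with the same center as $B$ and $c$ times its radius, and $D_r$ for the ball of radius $r$ about $0$ in $\R^m$. For a rectifiable $m$-varifold $V$ (see \cite{Si}) we set $\mu=\|V\|$ and $\nu=\|\delta V\|$, and we denote by $n$ a unit normal. The sine $|n\wedge n'|$ is a distance between hyperplanes. We set $W(V)=\int(1+|H|^p)d\mu$ if $\delta V=-H\mu$, and $W(V)=\infty$ otherwise. The constants $C_0,c_0$ depend only on $N$ and $p$.

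\begin{defi}
An integral varifold {\it bounds} a set $E$ in an open set $\Omega$ if $E$ has locally finite perimeter in $\Omega$ and $\partial^*E$ coincides there, up to an $\Hau^m$-null set, with the set where the multiplicity is odd. $\VV(E)$ is the class of integral varifolds that bound $E$ in $\R^N$.
\end{defi}

\begin{thm}[{\cite[6.4]{All}, \cite{Wh}}]\label{AW}
Let $V_h$ be integral varifolds that bound $E_h$ in $\Omega$, with locally equibounded mass and first variation. Along a subsequence, $V_h\to V$ and $E_h\to E$ in $L^1_{\rm loc}(\Omega)$, where $V$ is integral and bounds $E$ in $\Omega$.
\end{thm}

For $V$ integral, let $S_\delta$ be the set of $x\in\spt\mu$ such that $\nu(\overline B(x,r))>\delta\mu(\overline B(x,r))^{1-1/m}$ for some $r<20$. The isoperimetric inequality (see \cite{Me1}) and Besicovitch's theorem give, for $\delta\leq\delta_0(N)$,
\begin{equation}\label{low}
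\begin{gathered}
\mu(B(x,r))\geq c_0r^m\quad\text{for }x\in\spt\mu\setminus S_\delta,\ r\leq1,\\
\mu(S_\delta\cap B(a,50))\leq C_0\big(\nu(B(a,70))/\delta\big)^{m/(m-1)}.
\end{gathered}
\end{equation}
We use the Lipschitz approximation of Almgren and Brakke in the form due to Menne.

\begin{lemma}\label{lip}
Given $M,L>0$ there are $\delta\in(0,\delta_0]$, $\eps_0>0$ and $C$ with the following property. Let $V$ be integral, with
$$\mu(B(0,70))\leq M,\qquad\nu(B(0,70))\leq\eps_0,\qquad\int_{B(0,50)}|n\wedge e_N|^2d\mu\leq\eps_0^2 .$$
Then there are $h\in[20,21]$, $0\leq Q\leq C_0M$ and $L$-Lipschitz functions $u_1\leq\dots\leq u_Q$ from $D_{10}$ to $[-h,h]$ such that, in $\mathcal C=D_{10}\times[-h,h]$, the difference between $V$ and the sum of the graphs of the $u_k$ has total variation at most $C\mu(X)$. Here $X$ is the set of $x\in\overline{\mathcal C}$ such that $x\in S_\delta$ or $\int_{\overline B(x,r)}|n\wedge e_N|d\mu>\delta\mu(\overline B(x,r))$ for some $r<20$.
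\end{lemma}

\begin{proof}
The Lipschitz approximation lemma of \cite{Me2} gives this conclusion when $\mu(\mathcal C)$ is close to $Q|D_{10}|$ with $Q\geq1$ and layers of fixed thickness around the top and bottom of $\mathcal C$ have small mass. (We order the values of the $Q$-valued function and extend them to $D_{10}$.) For small $\eps_0$, compactness shows that $V$ is close in $B(0,45)$ to a sum of at most $C_0M$ horizontal hyperplanes. So it suffices to choose $\pm h$ away from their heights. If $Q=0$, then $\spt\mu\cap\mathcal C\subset S_\delta$ by \eqref{low}.
\end{proof}

\begin{defi}[Books]
A {\it book} $\BB$ is a varifold congruent to $\sum_j(\R_+v_j)\times\R^{m-1}$, where the $v_j\in\R^2$ are finitely many unit vectors, not necessarily distinct. The half-hyperplanes are its {\it pages} and their common edge is its {\it spine}. It is {\it balanced} if $\sum v_j=0$. A {\it binding} of $\BB$ is a smooth properly immersed surface without boundary in $\R^2\times\R$, periodic in the last variable, that coincides with $\sum_j(\R_+v_j)\times\R$ outside a vertical cylinder. We denote by $\gamma(\BB)$ the infimum of $\int|H|$ per unit height among bindings.
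\end{defi}

If the number of pages is even, then $\gamma(\BB)<\infty$, since pages can be joined in pairs. A flat end can be translated at arbitrarily small cost by bending it over a long distance, and it can be turned by an angle $\alpha$ at cost $\alpha$. Hence
\begin{equation}\label{turn}
|\gamma(\BB)-\gamma(\BB')|\leq\textstyle\sum_j\angle(v_j,v_j').
\end{equation}

\begin{lemma}\label{bind}
{\rm(i)} If $\BB$ is balanced and has an even number of pages, then $\gamma(\BB)=0$. For two distinct crossing hyperplanes the bindings can be taken embedded.

{\rm(ii)} Suppose that the cross-section of $\BB$ consists of the half-lines $\{z=a_kx,\ x<0\}$ and $\{z=b_kx,\ x>0\}$, $1\leq k\leq q$, with $|a_k|,|b_k|\leq\alpha\leq1$. Then
$$\gamma(\BB)\leq C(q)\alpha^{5/3}+\big|\textstyle\sum a_k-\sum b_k\big|.$$
\end{lemma}

\begin{proof}
(i) Two opposite pages form a plane and can be set aside. The remaining $v_j$, if any, are the edges of a convex polygon that is not a parallelogram. Every convex polygon with an even number of unit edges, other than certain parallelograms, defines a saddle tower \cite{Ka,PT}, \cite[Appendix]{MRT}. This is a singly periodic embedded minimal surface whose ends converge exponentially, up to a rotation, to translates of the half-planes $(\R_+v_j)\times\R$. We flatten its ends far away. For two crossing planes we use Scherk's surface.

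(ii) By \eqref{turn} we may assume that $\sum a_k=\sum b_k$ and that $\alpha$ is small. Order the $a_k$ decreasingly and the $b_k$ increasingly. Then $\phi_k=\sum_{i>k}(b_i-a_i)$ satisfies $0\leq\phi_k\leq C\alpha$ and $\phi_0=\phi_q=0$. Let
$$\Gamma_k(x,y)=\tfrac12\log\big(2\cosh x-2\cos(y-2\pi k/q)\big).$$
This function is harmonic away from its poles. It equals $|x|/2+O(e^{-|x|})$ at infinity and $\log r+O(r^2)$ at distance $r$ from a pole. The graphs of
$$w_k=\tfrac12(a_k+b_k)x+\phi_{k-1}\Gamma_{k-1}-\phi_k\Gamma_k+c_k$$
are asymptotic to translates of the pages. If $\phi_k>0$ we choose $c_{k+1}-c_k$ so that, near the poles of $\Gamma_k$,
$$w_{k+1}=z_k+\phi_k\log(2r/\phi_k)+O(\alpha r),\qquad w_k=z_k-\phi_k\log(2r/\phi_k)+O(\alpha r)$$
for some $z_k$. The catenoid $|z-z_k|=\phi_k\operatorname{arccosh}(r/\phi_k)$ has the same expansion, with error $O(\alpha^3r^{-2})$. We insert it for $r\leq\alpha^{2/3}$ and interpolate for $\alpha^{2/3}\leq r\leq2\alpha^{2/3}$, at cost $O(\alpha^{5/3})$. Elsewhere $|H|\leq C|\nabla w_k|^2|D^2w_k|$. This is $O(\alpha^3r^{-4})$ near the poles and $O(\alpha^3e^{-|x|})$ away from them, so its integral over a period is $O(\alpha^{5/3})$.
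\end{proof}

We call a varifold $P$ {\it tame} if it is a finite sum of compact semialgebraic pieces of $C^3$ hypersurfaces. By stratification \cite{BCR}, outside a set of dimension $m-2$ it consists of {\it faces}, with mean curvature $H_P$, and of smooth $(m-1)$-dimensional {\it ridges}. Near a ridge point $x$, $P$ is a sum of $C^3$ hypersurfaces bounded by the ridge, and has a tangent book $\BB_x$.

\begin{prop}\label{smooth}
Let $O$ be the complement of finitely many closed balls $B_j$ of radii $\rho_j\leq1$. Let $P$ be tame and bound a bounded set $A$ in $O$. Set
$$\kappa=\textstyle\sum_j\big(\rho_j^{m-1}+\|P\|(O\cap3B_j)/\rho_j\big).$$
Let $\Phi\geq0$ be $1$-Lipschitz with $\Phi(0)=0$. There are bounded smooth sets $A_i$, with boundaries in arbitrarily small neighborhoods of $\spt\|P\|\cup\bigcup2B_j$, such that
$$\limsup_i\int_{\partial A_i}\Phi(|H|)\leq\int_O\Phi(|H_P|)\,d\|P\|+\int_{O\cap\rm ridges}\gamma(\BB_x)\,d\Hau^{m-1}+C_0\kappa,$$
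and $\Hau^m\res\partial A_i$ converges to a measure within $C_0\kappa$ of $\|P\|\res O$ in total variation. If these conclusions are required only for the part of $\partial A_i$ in a given open set, the balls whose doubles miss that set can be omitted from $\kappa$.
\end{prop}

\begin{proof}
{\bf Step 1: Removing the ridges.} The books $\BB_x$, $x\in O$, have an even number of pages because $P$ bounds a set. Cover the ridges in $O$, up to a set of small $\Hau^{m-1}$-measure, by finitely many disjoint small cubes centered on them and aligned with them. In a cube of side $r$ we straighten the ridge and flatten each page with cut-off functions, so that $P$ becomes its tangent book in the concentric cube of side $(1-\delta)r$. These deformations have second derivatives bounded by $C(P,\delta)$. They cost $O(r^m)$, which is negligible against $r^{m-1}$, and the area ratios stay below a constant that depends only on $P$.

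Outside the smaller cubes, the union of the ridges and lower strata in $\overline O$ is a compact set of small $\Hau^{m-1}$-measure. We cover it by finitely many new balls whose contribution to $\kappa$ is small. In each smaller cube we replace the book by $\delta'\Sigma\times\R^{m-2}$, where $\Sigma$ is an almost optimal binding and $\delta'$ is so small that the mismatch on the boundary of the cube lies in the new balls. The cost per unit area of the spine is almost $\gamma(\BB_x)$. Outside the balls we now have an immersed hypersurface. It still bounds a set, since each modification adds a boundary modulo $2$.

{\bf Step 2: Removing self-intersections.} After enlarging the balls slightly, a $C^3$-small perturbation makes the immersion smooth and self-transverse. Its double points form a manifold of dimension $m-1$, and its triple points have dimension $m-2$. We repeat Step 1 with the embedded bindings of Lemma~\ref{bind}(i). This gives a set $A'$ whose boundary is, outside the balls, a smooth embedded hypersurface $M$.

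{\bf Step 3: Removing the balls.} Let $\zeta=\sum\zeta_j$ over all the balls, old and new, where $\zeta_j$ is a standard cut-off equal to $1$ on $\frac32B_j$ and supported in $2B_j$. For almost every $c\in(0,1)$ the level $\{\zeta=c\}$ is smooth and transverse to $M$. We take $A'\cap\{\zeta<c\}$ and round off its corner. The added total mean curvature is at most
$$\int_{\{\zeta=c\}}|H|\,d\Hau^m+C_0\Hau^{m-1}(M\cap\{\zeta=c\}).$$
By the coarea formula its mean over $c$ is at most $C_0\int|D^2\zeta|+C_0\int_M|\nabla\zeta|$, which is at most $C_0\kappa$ up to an arbitrarily small error. The areas added and removed are bounded in the same way. Each $\zeta_j$ contributes only in $2B_j$.
\end{proof}

\section{A smooth approximation theorem for integral varifolds}\label{approx}

\subsection{The Newtonian potential of a varifold}

Let $\II$ be the convolution with $|x|^{-m}$ in $\R^N$. For a positive measure $\sigma$, the number $\|\II\sigma\|_2^2$ is a constant times the Newtonian energy $\iint|x-y|^{1-m}d\sigma d\sigma$. The mean of $\II\sigma$ on a ball is at most $C_0$ times its value at any point of the ball, since this is true for the kernel. We fix a radial mollifier $\eta$, positive exactly on $B(0,1)$, and a subscript $r$ denotes mollification at scale $r$. For a vector field $v\in L^2_{\rm loc}$ we define the distribution
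$$\mathcal S(v)=\textstyle\sum_{i,j}\partial_i\partial_j(v_iv_j)-\Delta|v|^2 .$$
If $v=\nabla\phi$ is smooth, then $\mathcal S(v)=(\Delta\phi)^2-|D^2\phi|^2$.

\begin{thm}\label{reilly}
Let $\tilde V$ be a rectifiable $m$-varifold with finite weight $\tilde\mu$ and $\|\delta\tilde V\|\leq\tilde\nu$, where $\tilde\nu$ is finite and $\II\tilde\nu\in L^2$. Set
$$T=n\otimes n\,\tilde\mu,\qquad w=\nabla\Delta^{-1}\tilde\mu,\qquad R=T-Dw.$$
Then $R\in L^2(\R^N)$ and, for every $r>0$,
\begin{equation}\label{besov}
\|R\|_2^2+r^{-m-1}\iint_{|x-y|<r}|n(x)\wedge n(y)|^2\,d\tilde\mu\,d\tilde\mu\leq C_0\|\II\tilde\nu\|_2^2 .
\end{equation}
There is a finite measure $\lambda\geq0$ on $\spt\tilde\mu$ such that, for every ball $B$, $c\in\R^N$ and $\varphi\in C_c^\infty(B)$,
\begin{equation}\label{balance}
\Big|\big\langle\lambda+|R|^2-\mathcal S(w-c)+2\mdiv(R(w-c)),\varphi\big\rangle\Big|\leq C_0\|\varphi\|_\infty\int_B(\II|R|+|c|)\,d\tilde\nu .
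\end{equation}
\end{thm}

\begin{proof}
By the definition of the first variation, $\mdiv R=\mdiv T-\nabla\tilde\mu=\delta\tilde V$. Let
$$\Pi_r(x)=\tilde\mu_r^2-|T_r|^2=\iint\eta_r(x-y)\eta_r(x-y')\,|n(y)\wedge n(y')|^2\,d\tilde\mu(y)\,d\tilde\mu(y')\geq0.$$
Inserting $\tilde\mu_r=\mdiv w_r$ and $T_r=Dw_r+R_r$, we find
\begin{equation}\label{id}
\Pi_r+|R_r|^2=\mathcal S(w_r-c)-2\mdiv(R_r(w_r-c))+2(w_r-c)\cdot(\delta\tilde V)_r .
\end{equation}
The field $w_r$ vanishes at infinity, and $T_r$ is positive semidefinite. So for every unit vector $e$,
$$w_r(x)\cdot e=-\int_0^\infty e\cdot Dw_r(x+\xi e)e\,d\xi\leq\int_0^\infty|R_r|(x+\xi e)\,d\xi .$$
Integrating the positive part over $e$ gives $|w_r|\leq C_0\II|R_r|$.

Since $N\geq3$, both $w_r$ and $R_r$ belong to $L^2$. We can therefore integrate \eqref{id} over $\R^N$ with $c=0$:
$$\int\Pi_r+\|R_r\|_2^2\leq C_0\int\II|R_r|\,\tilde\nu_r\leq C_0\|R_r\|_2\|\II\tilde\nu\|_2 .$$
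The left-hand side is thus at most $C_0\|\II\tilde\nu\|_2^2$. This gives \eqref{besov}, because $\eta_r*\eta_r\geq c_0r^{-N}$ on $B(0,r)$.

Let $\lambda$ be a weak limit point of $\Pi_r$ as $r\to0$. We have $R_r\to R$ in $L^2$, and $w_r\to w$ in $L^2_{\rm loc}$ since $|w_r|\leq C_0\II|R|\in L^2_{\rm loc}$. Passing to the limit in \eqref{id} gives \eqref{balance}; for the last term we use $(\II|R|)_r\leq C_0\II|R|$.
\end{proof}

We now fix a rectifiable varifold $V$ with $W(V)<\infty$. When $p<m$ its density may be unbounded, so we first cut off a small part. Let $\varsigma=(1+|H|^p)\mu$, fix $d$ with $\max\{0,m-p\}<d<m-1$, and let $\Lambda\geq\max\{1,W(V)\}$. Set
$$r(x)=\sup\{r\geq0:\varsigma(B(x,r))\geq\Lambda r^d\}\leq r_\Lambda:=(W(V)/\Lambda)^{1/d},\qquad G=\{x:r(x)=0\}.$$
The monotonicity formula and H\"older's inequality give
$$\frac d{dr}\big(r^{-m}\mu(B(x,r))\big)^{1/p}\geq-\big(r^{-m}\varsigma(B(x,r))\big)^{1/p}.$$
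Let $\alpha_0=1-(m-d)/p>0$. Integrating from $r$ to $1$ and using H\"older's inequality again, we get
\begin{equation}\label{growth}
\mu(B(x,r))\leq C_0\Lambda r^m,\qquad\nu(B(x,r))\leq C_0\Lambda r^{m-1+\alpha_0}\qquad\text{for }r\geq r(x).
\end{equation}
By Vitali's lemma there are disjoint balls $B_i=B(x_i,r_i)$, with $r_i=r(x_i)$, such that each $x\notin G$ lies in some $3B_i$ with $r_i\geq r(x)/2$. As $\varsigma(B_i)\geq\Lambda r_i^d$,
\begin{equation}\label{small}
\Lambda\sum r_i^d\leq W(V),\qquad\Lambda\sum r_i^{m-1}\leq e_\Lambda:=W(V)r_\Lambda^{m-1-d},
\end{equation}
and $e_\Lambda\to0$ as $\Lambda\to\infty$. Let $\chi_i$ be a smooth cut-off that vanishes on $3B_i$, equals $1$ outside $4B_i$, and satisfies $|\nabla\chi_i|\leq2/r_i$. We set $\tilde V=(\prod_i\chi_i)V$. From now on $C$ and $c$ may depend on $\Lambda$.

\begin{lemma}\label{cut}
$\tilde V$ satisfies the assumptions of Theorem~\ref{reilly} with $\tilde\nu\ll\mu$. Moreover \eqref{growth} holds for all $r>0$ at the points of $\spt\tilde\mu$.
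\end{lemma}

\begin{proof}
The second claim holds because $\spt\tilde\mu\subset\overline G$. For the first we take $\tilde\nu=\nu\res G+2\sum\beta_i$, where $\beta_i=r_i^{-1}\mu\res(G\cap4B_i)$. By \eqref{growth}, $\nu\res G$ has bounded Newtonian potential, and $\beta_i$ has mass at most $Cr_i^{m-1}$ and potential at most $C\min\{1,(r_i/|x-x_i|)^{m-1}\}$. For $r\geq r_i$, disjointness gives
$$\sum_{j:\,r_j\leq r_i}\beta_j(B(x_i,r))\leq Cr_i^{m-1-d}\varsigma(B(x_i,6r))\leq Cr_i^{m-1-d}r^d .$$
Summing over dyadic $r$, the mutual energy of $\beta_i$ and $\sum_{r_j\leq r_i}\beta_j$ is at most $Cr_i^{m-1}$. This is summable by \eqref{small}.
\end{proof}

\subsection{Flat points and books}

Assume now that $V$ is integral. For $s>0$ we consider the lattice $sN^{-1/2}\mathbb Z^N$. We discard its points that lie in some $5B_i$ with $r_i\geq s/2$, and we call the others {\it nodes}. A node $a$ satisfies $r(a)\leq s$, so \eqref{growth} applies at $a$ for $r\geq s$. For $L\geq1$, the ball $B(a,Ls)$ meets $4B_i$ only if $r_i\leq Ls$. Hence, as $s\to0$,
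\begin{equation}\label{stray}
(\mu-\tilde\mu)\Big(\bigcup_aB(a,Ls)\Big)\leq C\sum_{r_i\leq Ls}r_i^m=o(s).
\end{equation}

Unless stated otherwise we {\it dilate space by $1/s$} and keep the same notation. Then $\mu(B(a,70))\leq C$ and $\nu(B(a,70))\leq Cs^{\alpha_0}$ at every node, while $\nu(\R^N)\leq Cs^{1-m}$. Estimate \eqref{besov} becomes
\begin{equation}\label{besov2}
\iint_{|x-y|<r}|n(x)\wedge n(y)|^2\,d\tilde\mu\,d\tilde\mu\leq Cr^{m+1}s^{1-m}.
\end{equation}
Set
$$\theta_a^2=\min_{|e|=1}\int_{B(a,50)}|n\wedge e|^2d\mu,$$
and let $e_a$ be a minimizer. We fix a small $\tau>0$ and then a much smaller $\eps>0$. A node is {\it flat} if $\theta_a\leq\eps$. At a flat node we use coordinates $(x',z)$ centered at $a$ with vertical direction $e_a$, and we apply Lemma~\ref{lip} with $L=\tau^2$. We obtain functions $u_k^a$, the {\it sheets} of $a$. We denote by $b_a$ the total variation of the difference between $V$ and their graphs in $\mathcal C$, and we set
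$$\vt_a^2=\sum_{a'\ {\rm flat},\ |a'-a|\leq2}\big(\theta_{a'}^2+\tau^{-2}b_{a'}\big).$$
The constants $C$ never depend on $\tau$, $\eps$ or $s$.

\begin{lemma}\label{sums}
We have $\sum_a\theta_a^2\leq Cs^{1-m}$ for small $s$. If $\eps$ is small enough in terms of $\tau$, then for small $s$
\begin{equation}\label{theta}
\vt_a\leq\tau^3\quad\text{for every flat }a,\qquad\sum_{a\ \rm flat}\vt_a^2\leq Cs^{1-m}.
\end{equation}
\end{lemma}

\begin{proof}
If $\mu(B(a,51))\geq c_0$, then $\theta_a^2\leq C\iint_{B(a,51)^2}|n(x)\wedge n(y)|^2d\mu d\mu$. Otherwise \eqref{low} gives $\theta_a^2\leq\mu(B(a,50))\leq C\nu(B(a,70))$. The first claim follows from \eqref{besov2} and \eqref{stray}.

Let $a$ be flat, let $\delta$ be given by Lemma~\ref{lip}, and let $Y_a=B(a,45)\cap\{|n\wedge e_a|>\delta/2\}$. By Besicovitch's theorem and \eqref{low},
$$b_a\leq C_\tau\mu(Y_a\setminus S_\delta)+C_\tau\nu(B(a,70))^{m/(m-1)}.$$
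In particular $b_a\leq C_\tau\eps^2+o(1)$, which gives the first bound in \eqref{theta}. The set of points of $B(a,50)$ where $|n\wedge e_a|>\delta/4$ has measure at most $16\eps^2/\delta^2$. Define $r$ by $c_0r^m=32\eps^2/\delta^2$. By \eqref{low}, almost every $x\in Y_a\setminus S_\delta$ satisfies
$$\int_{B(x,r)}|n(x)\wedge n(y)|^2d\mu(y)\geq c\,\delta^2r^m .$$
So \eqref{besov2} and \eqref{stray} give $\sum b_a\leq(C_\tau r+o(1))s^{1-m}$. Since $r\to0$ as $\eps\to0$, the second bound follows.
\end{proof}

Thus there are at most $C\eps^{-2}s^{1-m}$ non-flat nodes. This is too many to cut them out, so we have to identify what they look like. Let $\mathcal K$ be the set of balanced books with at most $C_0\Lambda$ pages such that $\int_{B(0,50)}|n\wedge e|^2\geq\eps^2$ for every unit $e$. Pages that meet $B(0,50)$ at a large distance $\xi$ from the spine make angles $O(1/\xi)$. So the spines of these books pass within $C/\eps$ of the origin, and $\mathcal K$ is compact. We fix a metric for the weak convergence of varifolds.

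\begin{prop}\label{books}
For all but $o(s^{1-m})$ non-flat nodes $a$, the translates of $V$ and $\tilde V$ by $-a$ are within $o(1)$ of one and the same book of $\mathcal K$.
\end{prop}

\begin{proof}
Otherwise, along a sequence $s\to0$, at least $c's^{1-m}$ non-flat nodes stay at a fixed distance from this conclusion, for some $c'>0$. In this proof we return to the original scale.

{\bf Step 1: Choice of a node.} Let
$$\omega(x,r)=\int_{B(x,r)}\frac{|(y-x)\cdot n(y)|^2}{|y-x|^{m+2}}\,d\mu(y).$$
By Lemma~\ref{cut} and the monotonicity formula, $\omega(\cdot,1)$ is bounded on $\spt\lambda$. So $\int\omega(x,r)d\lambda\to0$ as $r\to0$. For fixed $L$, the balls $B(a,Ls)$ around the non-flat nodes have bounded overlap. Their union has volume $O(s^2)$ and $\mu$-measure $O(s)$. The measures $|R|^2dx$ and $\II|R|\,\tilde\nu$ are finite and absolutely continuous with respect to volume and to $\mu$, so they tend to zero on this union. Using also \eqref{stray} and a diagonal argument, we can choose one of the exceptional nodes $a_s$ so that, for every $L$ and with $B=B(a_s,Ls)$,
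\begin{equation}\label{choice}
\int_B|R|^2dx+\int_B\II|R|\,d\tilde\nu+\int_B\omega(x,2Ls)\,d\lambda+\frac{(\mu-\tilde\mu)(B)}s=o(s^{m-1}).
\end{equation}

{\bf Step 2: Blow-up.} By \eqref{growth}, the rescalings of $V$ and $\tilde V$ at $a_s$ subconverge to one stationary integral varifold $V_\infty$. Let $c_s$ be the mean of $w$ on $B(a_s,s)$, and let $w^s(x)=w(a_s+sx)-c_s$. By \eqref{choice} the rescalings of $R$ tend to zero in $L^2_{\rm loc}$. So $w^s$ is bounded in $BV_{\rm loc}$, and it subconverges in $L^1_{\rm loc}$ to a field with derivative $n\otimes n\|V_\infty\|$. This field is the gradient of a convex function $\phi$.

The convergence also holds in $L^2_{\rm loc}$. Indeed, by Newton's theorem, $w-w_r$ is the convolution of $\tilde\mu$ with a kernel bounded by $C_0|x|^{-m}$ and supported in $\overline B(0,r)$. With the growth bound on $\tilde\mu$, this gives $\int_{B(0,L)}|w^s-(w^s)_r|^2\leq CrL^m$ for $r\leq1$, uniformly in $s$.

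We have $|c_s|\leq C(L)\II|R|(x)$ for $x\in B(a_s,Ls)$. So \eqref{balance} and \eqref{choice} show that the measures $s^{1-m}\lambda(a_s+s\,\cdot)$ converge to $\lambda_\infty=\mathcal S(\nabla\phi)$. This is a Hessian measure in the sense of \cite{TW}.

{\bf Step 3: The support of $\lambda_\infty$ spans at least $m-1$ dimensions.} Since $a_s$ is not flat, the normal of $V_\infty$ is not constant. So $\nabla\phi$ takes three values $p_1,p_2,p_3$ that are not collinear, and $\phi\geq\max_ip_i\cdot x-{\rm const}$. Choose the $(x_1,x_2)$-plane parallel to their triangle. Let $q$ range over a smaller concentric triangle, and let $|(x_3,\dots,x_N)|\leq1$ and $r\leq1$. Then $\phi_r(x)-q\cdot x$ attains its minimum over $(x_1,x_2)$ in a fixed disc. By the area formula, the integral of $\det(\partial_{ij}\phi_r)_{i,j\leq2}$ over that disc is bounded below. By convexity $\mathcal S(\nabla\phi_r)$ dominates this minor. Therefore $\lambda_\infty\neq0$.

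As $\nabla\phi$ is locally bounded, the definition of $\mathcal S$ gives $\lambda_\infty(B(x,r))=O(r^{m-1})$ locally uniformly. So $\lambda_\infty$ does not charge planes of dimension $m-2$, and its support contains $m$ affinely independent points.

{\bf Step 4: Conclusion.} By the third term of \eqref{choice}, for every $x\in\spt\lambda_\infty$ we have $(y-x)\cdot n(y)=0$ for $\|V_\infty\|$-almost every $y$. So $V_\infty$ is a cone with vertex $x$ \cite[\S19]{Si}. Having $m$ independent vertices, it is the product of $\R^{m-1}$ and a stationary integral cone of dimension one. Hence $V_\infty\in\mathcal K$, a contradiction.
\end{proof}

\subsection{Approximation near flat points}

We assume that $V$ bounds a set $E$ of finite measure. A flat node is {\it regular} if all lattice points within distance $2$ are flat nodes. Let $\mathcal O$ be the union of the balls $B(a,1)$ with $a$ regular.

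Let $\bar\eta$ be a radial mollifier supported in $D_1$, and let $f_k^a=u_k^a*\bar\eta$. We have $\int|\nabla u_k^a|^2\leq C(\theta_a^2+b_a)$, so $\|\nabla f_k^a\|_{C^4}\leq C\vt_a$. For each flat node and each sheet with $|f_k^a(0)|\leq9$ we choose a polynomial $y_k^a$ such that
\begin{equation}\label{height}
y_k^a=(f_k^a(x')-z)\big(1+O(\theta_a^2+b_a)\big)+O(b_a)\quad\text{on }B(a,3).
\end{equation}
Here and in the next lemma the errors are measured in $C^2$. Only finitely many nodes have sheets. For these we may replace $b_a$ by any larger positive number as long as \eqref{theta} persists, so such polynomials exist. Reversing $e_a$ changes their sign and their order.

\begin{lemma}\label{match}
Let $a$ be regular and $|a'-a|\leq2$. After orienting $e_{a'}$ like $e_a$ and shifting indices, the sheets of $a$ and $a'$ correspond one to one in $D_4\times(-6,6)$, consistently for all such nodes. With $f_k=f_k^a$ and $\vt=\vt_a$, for $|f_k(0)|\leq5$ we have
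\begin{equation}\label{form}
y_k^{a'}=(f_k(x')-z)\big(1+O(\vt^2)\big)+O(\tau^2\vt^2)\quad\text{on }B(a,1).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that some sheet meets $D_4\times(-10,10)$. Then $\mu(B(a,15))\geq c$, so the angle $\beta$ between $e_a$ and $e_{a'}$ is $O(\vt)$. All the sheets in question are therefore graphs over $D_4$ with slope $O(\tau^2)$, and there are at most $C$ of them. Hence each subinterval of $(-10,10)$ of length $1/4$ contains an interval $I$ of length $c$ such that $D_4\times I$ meets none of them. We call $D_4\times I$ a {\it gap}.

Outside a set of $x'$ of measure $O(\tau^2\vt^2)$, the sheets of $a$ and those of $a'$ both give the points of $V$ above $x'$, with multiplicity. So the two families have the same number of sheets between two gaps. We number all sheets starting from one gap, which gives the correspondence. Corresponding sheets differ by $O(\tau^2\vt^2)$ in $L^1(D_4)$.

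It remains to compare mollifications in the two frames. Mollification commutes with translations, so we may assume that the frames differ by a rotation in the $(x_1,z)$-plane and that $v=u_k^{a'}$ has mean zero. Then $\|v\|_2\leq C\vt$. In the frame of $a$, the graph of $v$ is the graph of
$$\hat v(x')=x_1\tan\beta+v(\xi')/\cos\beta,\qquad\text{where }|\xi'-x'|\leq C\big(\beta^2+\beta|v(x')|\big).$$
Since $v$ is $\tau^2$-Lipschitz, $\hat v=x_1\tan\beta+v+O(\tau^2\vt^2)$ in $L^1$. For the smooth function $v*\bar\eta$ the same formula holds with error $O(\vt^3)$ in $C^3$. So the graph of $f_k^{a'}$ is the graph of $f_k+O(\tau^2\vt^2)$ in the frame of $a$. The function $f_k^{a'}-z$, formed in the frame of $a'$, vanishes on this graph and has derivative $-1+O(\vt^2)$ along $e_a$. With \eqref{height} this gives \eqref{form}.
\end{proof}

\begin{prop}\label{flat}
If $\tau$ is small, there is a varifold $P$ in $\mathcal O$, locally tame and with bounded support, that bounds a bounded set $A$ in $\mathcal O$ and has the following properties.
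\begin{itemize}
\item[\rm(i)] For each regular node $a$, $P$ is in $B(a,1)$ a sum of graphs with slope $O(\tau)$, at distance $O(\tau)$ from the corresponding sheets of $a$.
\item[\rm(ii)] At each point $x\in B(a,1)$ of a face there is a probability measure $\mathfrak p_x\leq C\mu\res B(x,2)$ such that
$$|H_P(x)|\leq\int|H|\,d\mathfrak p_x+C\tau\big(\vt_a^2+\nu(B(a,70))\big).$$
\item[\rm(iii)] $\int_{\rm ridges}\gamma(\BB_x)\,d\Hau^{m-1}\leq C\tau s^{1-m}$.
\end{itemize}
\end{prop}

\begin{proof}
{\bf Step 1: Definition of $P$.} Let $(\zeta_a)$ be a lattice-periodic partition of unity with $\spt\zeta_a\subset B(a,1)$. Let $\psi$ be even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We take these functions semialgebraic and of class $C^3$. For a parameter $t\in[\tau,2\tau]$ we set, locally in $\mathcal O$,
$$y_k=\sum_a\zeta_ay_k^a,\qquad h_k=y_k-t\sum_j\sgn(k-j)\,\psi(y_j).$$
The function $y_k$ is the height of the $k$-th sheet above the current point, and it satisfies \eqref{form}.

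Near a point $x_0$, choose a gap below and a gap above $x_0$, at distances between $1/2$ and $3/4$. Number the sheets between them $1,\dots,Q$. For these indices $\psi(y_k)=1$, so
\begin{equation}\label{diff}
h_{k+1}-h_k=y_{k+1}-y_k-2t .
\end{equation}
For an interval $K$ of indices let $h_K$ be the mean of the $h_k$, $k\in K$. Let $\tilde h$ be the orthogonal projection of $(h_1,\dots,h_Q)$ onto the cone of nondecreasing sequences, that is,
$$\tilde h_k=\max_{i\leq k}\min_{l\geq k}h_{[i,l]}.$$
If $K=[i,l]$ is a maximal interval on which $\tilde h$ is constant, then this constant is $h_K$, and $h_l\leq h_K\leq h_i$. We define $P$ near $x_0$ as the sum of the hypersurfaces $\{\tilde h_k=0\}$.

We have $\tilde h_k=y_k+O(\tau)$, and for small $\tau$ the projection acts separately on the two sides of any gap. So $P$ does not depend on the choice of the gaps. It does not depend on the orientation either. By \eqref{form}, with primes denoting horizontal derivatives,
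\begin{equation}\label{der}
\partial_zh_K=-1+O(\tau),\qquad|\nabla'h_K|+|D'^2h_K|\leq C\vt,\qquad|\nabla'\partial_zh_K|\leq C\tau\vt,\qquad|\partial_z^2h_K|\leq C\tau .
\end{equation}
Hence $P$ is locally tame and (i) holds.

In a gap $\mu$ is at most $b_a$. By Poincar\'e's inequality, $\mathbf 1_E$ equals a constant $\iota$ there, outside a set of volume $O(b_a)$. We slice $E$ along vertical lines and use that $V$ bounds $E$. This shows that the constants of two gaps differ modulo $2$ by the number of sheets between them. With $\iota$ the constant of the lower gap, the formula
$$\mathbf 1_A\equiv\iota+\#\{k:\tilde h_k<0\}\pmod 2$$
therefore defines one set $A$ in $\mathcal O$, and $P$ bounds it. Far away there are no sheets and $\iota=0$, so $A$ is bounded.

{\bf Step 2: The faces.} Let $\Psi\in C_c^1(-10,10)$ and let $\mathcal J$ be the union of the ranges of the sheets $u_k=u_k^a$. We test the first variation of $V$ with the field $\xi\mapsto\bar\eta(x'-\xi')\Psi(\xi_N)e_a$. The graph of $u_k$ contributes
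$$\int\frac{\Psi(u_k)\nabla_{\xi'}\bar\eta\cdot\nabla u_k+\bar\eta\,\Psi'(u_k)|\nabla u_k|^2}{\sqrt{1+|\nabla u_k|^2}}\,d\xi'.$$
We have $\|u_k-f_k(x')\|_2\leq C\vt$, $|\nabla u_k|\leq\tau^2$ and $b_a\leq\tau^2\vt^2$. Therefore
\begin{equation}\label{eq}
\sum_k\Psi(f_k(x'))\Delta f_k(x')=\int\bar\eta\,\Psi\,H\cdot e_a\,d\mu+O\Big(\tau^2\|\Psi\|_{C^1}+\sup_{\mathcal J}|\Psi'|\Big)\vt^2 .
\end{equation}

Let $x=(x',z)$ lie on a face, and let $K=[i,l]=\{k:\tilde h_k(x)=0\}$. The face is part of $\{h_K=0\}$. By \eqref{der},
$$|H_P|\leq(1+C\tau)|\Delta'h_K|+C\tau\vt^2.$$
For $k\in K$ we have $f_k-z=O(\tau)$, so \eqref{form} gives $\Delta'y_k=\Delta f_k+O(\tau\vt^2)$. For every $j$ it gives $\Delta'\psi(y_j)=\psi'(f_j-z)\Delta f_j+O(\vt^2)$. Where $\psi'(f_j-z)\neq0$, we have $\sgn(k-j)=-\sgn(f_j-z)$. Thus
$$\Delta'h_K=\frac1{\#K}\sum_{k\in K}\Delta f_k+t\sum_j(\psi'\sgn)(f_j-z)\,\Delta f_j+O(\tau\vt^2).$$
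By \eqref{eq} the second term is at most $C\tau(\vt^2+\nu(B(a,70)))$.

For the first term we use that the block $K$ is isolated. If $l<Q$, then $h_l\leq0<\tilde h_{l+1}\leq h_{l+1}$, so $y_{l+1}-y_l>2t$ by \eqref{diff}. If $l=Q$ the next sheet lies beyond a gap. The same holds below $i$. Sheets oscillate by only $O(\tau^2)$. So we can choose $0\le\Psi\le1$ supported within $O(\tau)$ of $z$, with $\|\Psi\|_{C^1}\leq C/\tau$, equal to $1$ near the ranges of the $u_k$ with $k\in K$ and to $0$ near the other ranges. Then \eqref{eq} gives
$$\sum_{k\in K}\Delta f_k=\int\bar\eta\,\Psi\,H\cdot e_a\,d\mu+O(\tau\vt^2).$$
Moreover $\int\bar\eta\Psi\,d\mu=\#K+O(\vt^2)$. This proves (ii), with $\mathfrak p_x$ proportional to $\bar\eta\Psi\mu$.

{\bf Step 3: The ridges.} Let $x\in B(a,1)$ be a generic ridge point and $K=\{k:\tilde h_k(x)=0\}$. On each side of the ridge the faces are sets $\{h_{K'}=0\}$ with multiplicity $\#K'$, where the $K'$ form a partition of $K$. We have
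$$|\nabla h_{K'}-\nabla h_K|\leq C\vt,\qquad\sum\#K'\,(\nabla h_{K'}-\nabla h_K)=0.$$
So, with respect to the hyperplane $\nabla h_K^\perp$, the pages have slopes $O(\vt)$, and their sum on each side is $O(\vt^2)$. By Lemma~\ref{bind}(ii), $\gamma(\BB_x)\leq C\vt^{5/3}$.

If both partitions are trivial then $\gamma(\BB_x)=0$. Otherwise $h_{K'}(x)=h_{K''}(x)=0$ for two disjoint intervals. Let $y_{K'}$ be the mean of the $y_k$ over $K'$ and $c_{K'}$ the midpoint of $K'$. By \eqref{diff},
$$\mathfrak t(x)=t,\qquad\text{where }\mathfrak t=\frac{y_{K''}-y_{K'}}{2(c_{K''}-c_{K'})}.$$
The function $\mathfrak t$ does not depend on $t$, and $|\nabla\mathfrak t|\leq C\vt$. Substituting $\mathfrak t$ for $t$ in the equation $h_{K'}=0$, we see that $x$ lies on a Lipschitz graph that does not depend on $t$. By the coarea formula for $\mathfrak t$ on this graph, the measure of these ridges in $B(a,1)$ has mean at most $C\vt/\tau$ over $t\in[\tau,2\tau]$. Hence, for some $t$,
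$$\int_{\rm ridges}\gamma(\BB_x)\,d\Hau^{m-1}\leq C\tau^{-1}\sum_a\vt_a^{8/3}\leq C\tau\sum_a\vt_a^2 ,$$
and (iii) follows from \eqref{theta}.
\end{proof}

\subsection{Approximation by smooth sets}

We can now prove the main theorem.

\begin{thm}\label{main}
Let $N\geq3$, $p>1$, $|E|<\infty$, and let $V\in\VV(E)$ satisfy $W(V)<\infty$. Let $\Phi:[0,\infty)\to[0,\infty)$ be nondecreasing and Lipschitz. There are bounded open sets $E_h$ with smooth boundary such that $|E_h\triangle E|\to0$, $\partial E_h\to V$ as varifolds, $\Hau^m(\partial E_h)\to\mu(\R^N)$, $\partial E_h$ lies within distance $1/h$ of $\spt\mu$, and
$$\limsup_{h\to\infty}\int_{\partial E_h}\Phi(|H|)\,d\Hau^m\leq\int\Phi(|H|)\,d\mu .$$
If $\Phi$ is convex, the integrals converge to the right-hand side.
\end{thm}

\begin{proof}
We may assume that $\Phi$ is $1$-Lipschitz with $\Phi(0)=0$. The construction does not depend on $\Phi$, and we apply the estimates to $\Phi(r)=r$ as well. We choose, in this order: $\Lambda$ large; a compactly supported Lipschitz function $g\geq0$ close to $|H|$ in $L^1(\mu)$; $\tau$ small; $\eps$ small; $\rho\gg1/\eps$; and $\ell\gg\rho$. Then we let $s\to0$.

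{\bf Step 1: Book cubes.} In the dilated space consider the measure
$$d\pi(x)=\Big(\int_{B(x,200)}|n(x)\wedge n(y)|^2d\tilde\mu(y)\Big)d\tilde\mu(x).$$
By \eqref{besov2} its mass is at most $Cs^{1-m}$. Partition $\R^N$ into cubes $J$ of side $\ell$. By averaging over translations of the grid, we can assume that the $20\rho$-neighborhood of their faces has $\pi$-measure at most $C\rho\ell^{-1}s^{1-m}$.

We call $J$ a {\it book cube} if it contains a non-flat node $a_J$ that satisfies the conclusion of Proposition~\ref{books}. In the concentric cube $3J$, both $V$ and $\tilde V$ are then within $o(1)$ of a balanced book $\BB_J$. Its spine $Z_J$ passes within $C/\eps$ of $a_J$. All nodes of $2J$ at distance at least $\rho/4$ from $Z_J$ are flat. Since the book is invariant along $Z_J$,
\begin{equation}\label{pi}
\pi(B(x,\rho))\geq c\,\eps^2\rho^{m-1}\qquad\text{for }x\in Z_J\cap2J .
\end{equation}
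In particular $\sum_J\Hau^{m-1}(Z_J\cap2J)\leq C\eps^{-2}s^{1-m}$.

{\bf Step 2: Filling the tubes.} Let $a\in J$ be a node with $\rho/2\leq\dist(a,Z_J)\leq2\rho$. Near $a$ the pages are pieces of hyperplanes that are disjoint or equal. By the Arzel\`a--Ascoli theorem, the functions $f_k^a$ with $|f_k^a(0)|\leq9$ are within $Cb_a+o(1)$ of the affine functions that describe these pages. We increase $b_a$ by $o(1)$ at these $O(s^{1-m})$ nodes, which does not affect \eqref{theta}. Then \eqref{height} allows us to take for $y_k^a$ the signed distance to the corresponding page. We apply Proposition~\ref{flat} with this choice.

We cut out three families of balls:
\begin{itemize}
\item[(a)] the balls $B(x_i,5r_i+10\rho)$ with $r_i\geq1/2$, in the dilated space;
\item[(b)] the balls of radius $10$ around the non-flat nodes that lie in no book cube;
\item[(c)] for each book cube, the balls of radius $2\rho$ around a maximal $\rho$-separated subset of $\{x\in J:\dist(x,Z_J)\leq3\rho,\ \dist(x,\partial J)\leq10\rho\}$.
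\end{itemize}
Let $O$ be the complement of their closures. Every point of $\overline O$ lies in $\mathcal O$ or in a tube $J\cap\{\dist(\cdot,Z_J)<\rho\}$.

Consider a cross-section of a tube that meets $\overline O$. Near its boundary circle the $y_k$ are exactly the signed distances to the pages. So $P$ is invariant along $Z_J$ there, and it has one sheet for each page. This sheet is at distance $O(\tau)$ from the page. It makes an angle $O(1/\rho)$ with the page, because all the normals that enter $\nabla h_K$ agree up to $O(1/\rho)$.

Inside the tube we redefine $P$ by joining each sheet to $Z_J$ with a flat strip, and we extend $A$ radially. The result is the restriction to $O$ of a tame varifold, still denoted by $P$, that bounds $A$ in $O$. The new ridges lie on the spines and on the boundaries of the tubes. Their books have an even number of pages and are within $O(1/\rho)$ of balanced books. By Lemma~\ref{bind}(i) and \eqref{turn}, their total cost is at most $C\eps^{-2}\rho^{-1}s^{1-m}$.

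{\bf Step 3: The cost of the balls.} By construction $\|P\|(O\cap B(x,1))\leq C_0\mu(B(x,60))$ for all $x$. By \eqref{small} there are $O(s^{-d})=o(s^{1-m})$ balls of type (a). By \eqref{growth} and \eqref{small} they contribute $(C_0e_\Lambda+o(1))s^{1-m}$ to $\kappa$. There are $o(s^{1-m})$ balls of type (b), by Proposition~\ref{books}, and each contributes at most $C$. Each ball of type (c) contributes at most $C\rho^{m-1}$. By \eqref{pi} and the choice of the grid, their total is at most $C\eps^{-2}\rho\ell^{-1}s^{1-m}$.

{\bf Step 4: Conclusion.} We return to the original scale. Steps 2 and 3 and Proposition~\ref{flat}(iii) give
\begin{equation}\label{tot}
\int_{O\cap\rm ridges}\gamma(\BB_x)\,d\Hau^{m-1}+\kappa\leq C_0e_\Lambda+C\tau+C\eps^{-2}\big(\rho^{-1}+\rho\ell^{-1}\big)+o(1).
\end{equation}
By Proposition~\ref{flat}(i), at a regular node away from the tubes the integrals of $\zeta_a$ for $\|P\|$ and $\mu$ differ by at most $C\tau\mu(B(a,50s))+Cb_as^m$. The tubes and the balls (b) and (c) carry mass $O(s)$, and the balls (a) carry at most $C_0e_\Lambda+o(1)$. So the bounded-Lipschitz distance between $\|P\|\res O$ and $\mu$ is at most $C_0e_\Lambda+C\tau+o(1)$.

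The strips have no curvature. On the other faces we write $\Phi(|H_P|)\leq\Phi(g)+(|H_P|-g)^+$. We estimate the first term by the comparison of masses above, and the second by Proposition~\ref{flat}(ii) and \eqref{theta}. This gives
\begin{equation}\label{tot2}
\int_O\Phi(|H_P|)\,d\|P\|\leq\int\Phi(|H|)\,d\mu+C\int\big||H|-g\big|\,d\mu+C(g)\tau+o(1).
\end{equation}
With our order of choices, all the errors in \eqref{tot} and \eqref{tot2} are arbitrarily small. The support of $P$ and all the balls lie within $C_0r_\Lambda+o(1)$ of $\spt\mu$. Proposition~\ref{smooth} now gives smooth sets $E_h$ with the required energy bound and with bounded total mean curvature, such that $\Hau^m\res\partial E_h\to\mu$ narrowly.

By Theorem~\ref{AW}, any limit of $\partial E_h$ is integral with weight $\mu$, hence equals $V$. It bounds the corresponding local limit $E'$ of $E_h$. So $E\triangle E'$ has zero perimeter and finite measure, and $E'=E$. Since the boundary measures are tight, the isoperimetric inequality gives $|E_h\triangle E|\to0$. For convex $\Phi$ the opposite inequality follows from lower semicontinuity \cite[Thm 2.34]{AFP}.
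\end{proof}

\section{Representation of the relaxed functionals}\label{relax}

\subsection{A varifold formula for $\widehat W$}

\begin{thm}\label{formula}
Let $N\geq3$ and $p>1$. For every set $E\subset\R^N$ of finite measure,
$$\widehat W(E)=\inf\{W(V):V\in\VV(E)\},$$
and the infimum is attained when it is finite.
\end{thm}

\begin{proof}
If $V\in\VV(E)$, Theorem~\ref{main} with $\Phi=\Phi_k$ gives $\overline{W_k}(E)\leq W(V)$ for every $k$.

Conversely, let $\widehat W(E)<\infty$. Choose smooth sets $E_k\to E$ with $W_k(E_k)\leq\widehat W(E)+1/k$. By Theorem~\ref{AW} their boundaries subconverge to some $V\in\VV(E)$. Let $-H\mu$ and $\delta^sV$ be the absolutely continuous and singular parts of $\delta V$. Since $\Phi_j\leq\Phi_k$ for $k\geq j$, \cite[Thm 2.34]{AFP} gives
$$\int\big(1+\Phi_j(|H|)\big)d\mu+pj^{p-1}\|\delta^sV\|(\R^N)\leq\widehat W(E).$$
Letting $j\to\infty$, we get $\delta^sV=0$ and $W(V)\leq\widehat W(E)$.
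\end{proof}

\subsection{Connections between $\widehat F$ and $\widehat W$}

We write $W_\Phi$ and $F_\Phi$ for the functionals with integrand $1+\Phi(|H|)$. The choice $\Phi(r)=r$ gives the generalized Willmore functional with exponent $1$.

\begin{thm}\label{coarea}
Let $N\geq3$ and let $u\in BV(\R^N)$ be continuous, nonnegative and compactly supported. Assume that for almost every $t>0$ the unit-density varifold $V_t$ on $\partial^*\{u>t\}$ satisfies $W(V_t)<\infty$. Then, for every convex nondecreasing Lipschitz function $\Phi\geq0$,
$$\overline{F_\Phi}(u)=\int_0^\infty W_\Phi(V_t)\,dt,\qquad\text{and}\qquad\widehat F(u)=\int_0^\infty W(V_t)\,dt=\int_0^\infty\widehat W(\{u>t\})\,dt .$$
\end{thm}

\begin{proof}
The lower bound is the argument of \cite{AM,LM}. A varifold that bounds $\{u>t\}$ has multiplicity at least $1$ on $\partial^*\{u>t\}$. If it has bounded first variation, its mean curvature agrees there almost everywhere with that of $V_t$, by Menne's locality theorem \cite{Me3}. With Theorems~\ref{AW} and~\ref{main} this gives $\overline{W_\Phi}(\{u>t\})=W_\Phi(V_t)$. Fatou's lemma and the coarea formula then give $\overline{F_\Phi}(u)\geq\int W_\Phi(V_t)dt$.

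For the upper bound let $\delta>0$. By averaging, choose $t_0\in(0,\delta)$ so that the levels $t_i=t_0+i\delta$ satisfy the assumption and $\delta\sum W_\Phi(V_{t_i})\leq\int W_\Phi(V_t)dt$. The finitely many nonzero $V_{t_i}$ are supported in the disjoint compact sets $\{u=t_i\}$. So the sets $E_h^i$ given by Theorem~\ref{main} have disjoint boundaries for large $h$. As in \cite{MN1}, we smooth $\delta\sum_i\mathbf 1_{E_h^i}$ across each boundary by a monotone function of the signed distance. The level sets are parallel hypersurfaces, so the energy is arbitrarily close to $\delta\sum_iW_\Phi(E_h^i)$. We let $h\to\infty$ and then $\delta\to0$. The formula for $\widehat F$ follows by monotone convergence.
\end{proof}

\section{The approximation problem on a bounded domain}\label{bounded}

A nonzero stationary varifold in $\R^N$ has infinite mass, so the stationary case needs a local statement.

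\begin{thm}\label{local}
Let $N\geq3$ and let $V$ be a stationary integral $(N-1)$-varifold in a ball $\Omega\subset\R^N$. The following are equivalent.
\begin{itemize}
\item[\rm(i)] $V$ is a cycle modulo $2$, that is, it bounds a set in $\Omega$.
\item[\rm(ii)] For every ball $\Omega'\subset\subset\Omega$ there are smooth closed embedded hypersurfaces $M_h$ that converge to $V$ as varifolds in $\Omega'$, with $\int_{M_h\cap\Omega'}|H|\,d\Hau^m\to0$.
\end{itemize}
In particular {\rm(ii)} always holds for $2V$.
\end{thm}

\begin{proof}
That (ii) implies (i) is Theorem~\ref{AW}.

Assume (i). Choose a ball $\Omega_1$ with $\Omega'\subset\subset\Omega_1\subset\subset\Omega$ and a cut-off $\zeta\in C_c^\infty(\Omega)$ equal to $1$ near $\overline{\Omega_1}$. The rectifiable varifold $\zeta^2V$ has finite energy for $p=2$. Theorem~\ref{reilly} and Lemma~\ref{cut} do not use integrality, so they apply to it. The later steps use integrality and parity only near the nodes. We keep only the nodes in $\Omega_1$, near which $\zeta^2V=V$ and $H=0$, and we take $g=0$.

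In the proof of Theorem~\ref{main} we add a fixed finite family of balls that cover a neighborhood of $\partial\Omega_1$ and whose doubles miss $\Omega'$. We set $P=0$ and $A=\emptyset$ outside $\Omega_1$. By the last assertion of Proposition~\ref{smooth}, these balls do not affect the estimates in $\Omega'$. So \eqref{tot} and \eqref{tot2} give (ii).
\end{proof}

\end{document}
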